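\documentclass[11pt,reqno]{amsart}

\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\calB}{\mathcal B}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\calL}{\mathcal L}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\newcommand{\dS}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\pt}{\partial_t}
\newcommand{\ps}{\partial_s}
\newcommand{\ud}{\,\mathrm{d}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

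\title[Dynamics above the ground state for low power Klein-Gordon equations]{Global dynamics above the ground state energy for focusing Klein-Gordon equations with low power nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We classify the solutions to the focusing Klein-Gordon equation whose energy is at most slightly larger than that of the soliton. The result covers every power $p>1$ on the line, in particular the cubic equation, and all mass-subcritical and mass-critical powers in dimensions $d\le 4$. No symmetry is assumed. Each such solution blows up, or is global and eventually stays away from the solitons, or is trapped by them. The trapped solutions form a Lipschitz hypersurface, which is exactly the threshold for blowup.

A classification of this kind was known for mass-supercritical powers, where the virial identity prevents a solution from returning to the solitons. For lower powers the virial identity has no sign, and we use radiation instead. We prove by unique continuation from infinity that the global branch of the unstable manifold of the soliton emits energy at positive speed, and we prove by a maximum principle that the emitted energy cannot be reassembled.
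\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Main result}

We study real-valued solutions to the focusing Klein-Gordon equation
\begin{equation} \label{equ:KG}
 (\pt^2-\Delta+1)u=|u|^{p-1}u, \quad (t,x)\in\R\times\R^d,
\end{equation}
in the range
\begin{equation} \label{equ:range}
 1<p<\infty \ \text{ if } d=1, \qquad 1<p\le 3 \ \text{ if } d=2, \qquad 1<p\le \tfrac{d}{d-2} \ \text{ if } d\ge 3.
\end{equation}
The equation is locally well-posed for $\vec u=(u,\pt u)$ in $\calH:=H^1\times L^2$, and it conserves the energy
\begin{equation*}
 E(\vec u)=\int_{\R^d}\Bigl(\frac12(\pt u)^2+\frac12|\nabla u|^2+\frac12u^2-\frac{|u|^{p+1}}{p+1}\Bigr)\ud x.
\end{equation*}
Let $Q$ be the soliton, that is, the positive radial $H^1$ solution to $-\Delta Q+Q=Q^p$. The case that motivates this work is $d=1$, $p=3$, where $Q(x)=\sqrt2\sech(x)$. We write $E(Q):=E(Q,0)$ and
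\begin{equation*}
 \calS:=\bigl\{(\pm Q(\cdot-y),0) \,\big|\, y\in\R^d\bigr\}, \qquad \dS(\vec u):=\operatorname{dist}_{\calH}(\vec u,\calS).
\end{equation*}
The linearized operator $L=-\Delta+1-pQ^{p-1}$ has exactly one negative eigenvalue $-\nu^2$, so the soliton has one exponentially unstable direction.

For energies below $E(Q)$, Payne-Sattinger~\cite{PS} showed that the phase space splits into a region of global existence and a region of blowup. Above $E(Q)$ the two regions communicate through a neighborhood of $\calS$, and a solution could conceivably pass through this neighborhood any number of times. For certain powers above the mass-critical exponent $1+\frac4d$, the dynamics in this regime are understood.

\begin{theorem}[Nakanishi-Schlag~\cite{NS1}, Krieger-Nakanishi-Schlag~\cite{KNS}] \label{thm:NS}
Let $d=3$ and $p=3$, or let $d=1$ and $p>5$. There exists $\varepsilon>0$ such that every radial, respectively even, solution to \eqref{equ:KG} with energy less than $E(Q)+\varepsilon^2$ either blows up, or scatters to zero, or is trapped by $\pm Q$, in each time direction. All nine combinations occur.
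\end{theorem}

Much work has since gone into lower powers, with the aim of describing the solutions that \emph{remain} near $Q$. For the cubic equation on the line, the even ones form a Lipschitz manifold of codimension one by the argument of Kowalczyk-Martel-Mu\~noz~\cite{KMM}. L\"uhrmann-Schlag~\cite{LS} and Palacios-Pusateri~\cite{PP} obtained decay estimates near $Q$ on exponentially long time intervals. What happens to the solutions that \emph{leave} a neighborhood of $Q$ has remained open for $p\le 1+\frac4d$. In particular, it was not known whether this manifold is the threshold for blowup, as the numerical study of Bizo\'n-Chmaj-Szpak~\cite{BCS} suggests.

Our main result answers these questions. Let $T_+$ denote the maximal forward time of existence, and set $\calH^\varepsilon:=\{\vec u\in\calH \,|\, E(\vec u)<E(Q)+\varepsilon^2\}$.

\begin{theorem} \label{thm:main}
Assume \eqref{equ:range}. There exist $\varepsilon_0,r_0,C>0$ such that for $0<\varepsilon\le\varepsilon_0$ every solution to \eqref{equ:KG} with data in $\calH^\varepsilon$ has exactly one of the following properties:
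\begin{itemize}
 \item[($\calB$)] $T_+<\infty$;
 \item[($\calG$)] $T_+=\infty$, the solution is bounded in $\calH$ for $t\ge0$, and for all large $t$ we have $\dS(\vec u(t))\ge r_0$ and $\|u(t)\|_{L^{p+1}}<\|Q\|_{L^{p+1}}$;
 \item[($\calT$)] $T_+=\infty$, and $\dS(\vec u(t))\le C\varepsilon$ for all large $t$.
\end{itemize}
The corresponding sets of data $\calB$ and $\calG$ are open. The set $\calT$ is a Lipschitz hypersurface, and it is the boundary in $\calH^\varepsilon$ both of $\calB$ and of $\calG$. The same holds backward in time, and all nine combinations of forward and backward behavior occur.
\end{theorem}

By a Lipschitz hypersurface we mean a set which near each of its points is the image, under the flow for a fixed time, of a Lipschitz graph over a closed hyperplane of $\calH$. Theorem~\ref{thm:main} rests on the following one-pass theorem, which excludes all almost homoclinic and almost heteroclinic orbits.

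\begin{theorem} \label{thm:onepass}
Assume \eqref{equ:range}. There exist $r_0,C_0>0$ such that for $0<r\le r_0$ and for every solution to \eqref{equ:KG} on an interval $[t_1,t_2]$,
\begin{equation*}
 \max\bigl\{\dS(\vec u(t_1)),\dS(\vec u(t_2))\bigr\}\le r \quad\Longrightarrow\quad \sup_{t_1\le t\le t_2}\dS(\vec u(t))\le C_0r.
\end{equation*}
\end{theorem}

The mechanism behind it is that the soliton cannot decay without radiating.

\begin{theorem} \label{thm:radiation}
Assume \eqref{equ:range}. Let $W\not\equiv Q$ be a solution to \eqref{equ:KG} on $\R\times\R^d$ such that $\vec W(t)\to(Q,0)$ exponentially in $\calH$ as $t\to-\infty$, and such that $\|W(t)\|_{L^{p+1}}\le\|Q\|_{L^{p+1}}$ for all $t$. Then for every unit vector $e\in\R^d$ and every $0<\sigma<\nu/\sqrt{1+\nu^2}$,
\begin{equation*}
 \limsup_{t\to\infty}\int_{x\cdot e>\sigma t}\bigl((\pt W)^2+|\nabla W|^2+W^2\bigr)\ud x>0.
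\end{equation*}
\end{theorem}

Some comments on these statements are in order.

\begin{remark}
We make no assumption on internal modes or threshold resonances of $L$. For $d=1$, $p=3$ the even solutions in $\calT$ lie from some time on, and up to sign, on the manifold of \cite[Theorem~2]{KMM}, see \cite[Theorem~1.1]{LS}. Theorem~\ref{thm:main} thus identifies this manifold as the threshold for blowup. In this case $\nu=\sqrt3$, and Theorem~\ref{thm:radiation} applies to all speeds $\sigma<\frac{\sqrt3}{2}$.
\end{remark}

\begin{remark}
In contrast to Theorem~\ref{thm:NS}, we do not claim that the solutions in $\calG$ scatter, or even that they decay. Decay would in particular exclude spatially localized time-periodic solutions of small energy, which for low powers is a well-known problem of its own~\cite{SK,GGSZ}. Nor do we prove convergence in the case $\calT$, so the conjecture in \cite{LS} on the decay rate is not addressed here. For even solutions on the line, local convergence in the case $\calT$ follows from \cite{KMM} if $p>3$ and from \cite{CMMS} if $\frac53<p\le2$.
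\end{remark}

\subsection{References}

The classification of the dynamics slightly above the ground state energy is due to Nakanishi-Schlag~\cite{NS1,NSbook}, who also removed the radial assumption for the cubic equation in three dimensions~\cite{NS2}. It was preceded by the scattering results below that energy of Ibrahim-Masmoudi-Nakanishi~\cite{IMN} and, for the energy-critical wave equation, by the study of threshold solutions of Duyckaerts-Merle~\cite{DM}. See G\'omez-Krieger~\cite{GK} for recent work on the dynamics near the threshold in three dimensions. Local invariant manifolds are constructed in \cite{BJ,NS3,KMM}. To our knowledge, the literature contains no one-pass theorem for \eqref{equ:KG} with $p\le1+\frac4d$.

For asymptotic stability on the center-stable manifold in one dimension we refer to \cite{KNS,KMM,LL,KP,CMMS,LS,PP}, and for related recent progress on kinks without symmetry to \cite{CLY}. The decay of an unstable soliton into a long-lived localized oscillation is studied numerically in \cite{MR}.

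\subsection{Main difficulties}

\subsubsection{Failure of the virial identity}

The proof of Theorem~\ref{thm:NS} excludes a return to $\calS$ by integrating a localized virial identity. Its main term
\begin{equation*}
 \|\nabla u\|_{L^2}^2-\frac{d(p-1)}{2(p+1)}\|u\|_{L^{p+1}}^{p+1}
\end{equation*}
is positive on the side of global existence when $p>1+\frac4d$. For $p=1+\frac4d$ it vanishes on the whole family $\lambda^{d/2}Q(\lambda\,\cdot)$. For $p<1+\frac4d$ it takes negative values arbitrarily close to the origin of $H^1$. This reflects the actual dynamics: a solution leaving $Q$ is expected to settle into a localized oscillation of very long lifetime, along which the virial functional is far from monotone.

\subsubsection{Detecting radiation}

A return should nevertheless be impossible because some energy escapes on the way. However, the solution $W$ in Theorem~\ref{thm:radiation} is large and not explicit, and there is no small parameter in which to expand. For wave equations one can detect radiation outside of a light cone, as in the channel of energy method of Duyckaerts-Kenig-Merle~\cite{DKM}. Klein-Gordon waves travel at speeds less than one, so no energy remains there.

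\subsubsection{Absence of a small data theory}

Once some energy has escaped, it has to be kept away for arbitrarily long times. For $p<1+\frac4d$ a small energy does not make the nonlinearity perturbative on long time intervals. The emitted waves may form bound clusters, and they cannot be compared with free waves.

\subsection{Overview of the proof}

\subsubsection{Approximate convexity}

After integration in all but one space variable, the conservation laws for energy and momentum say that the stress-energy tensor is given by the Hessian of a function $\chi(t,s)$, an analogue of the Airy stress function. Up to a smoothing, $\chi(t,s)$ is the integral of the energy density against $(x_1-s)_+$. For a gas of free particles $\chi$ would be convex, and convexity prevents escaped energy from being reassembled. The focusing nonlinearity destroys convexity where the solution is concentrated. Our observation is that a slowly varying function can touch $\chi$ from above only at points where the energy density is small. As in the theory of viscosity solutions~\cite{CIL}, these are the only points that matter. This gives convexity at large scales up to an error with a power gain, without any dispersive estimate (Section~\ref{sec:convexity}).

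\subsubsection{Unique continuation from infinity}

Suppose that $W$ does not radiate into a wedge $\{x_1>\sigma t\}$. Approximate convexity shows that $W$ decays there faster than any power. A Carleman estimate upgrades this to exponential decay, and a division argument for Fourier-Laplace transforms then increases the exponent. Eventually $W-Q$ decays faster in $x_1$ than the unstable eigenfunction of $L$, which is a contradiction (Sections~\ref{sec:linear} and~\ref{sec:radiation}).

The approximation of exponential weights by polynomial ones is taken from Froese-Herbst~\cite{FH}, and division arguments are classical in Rellich-type theorems~\cite{Hor}. Martel-Merle~\cite{MM} played a precise exponential tail against a faster decay estimate to prove the inelasticity of soliton collisions for the quartic KdV equation.

\subsubsection{Compactness and conclusion}

A sequence of almost homoclinic orbits converges to a solution $W$ as in Theorem~\ref{thm:radiation}. By approximate convexity this limit cannot radiate, which proves Theorem~\ref{thm:onepass} (Section~\ref{sec:onepass}). Theorem~\ref{thm:main} then follows along the lines of \cite{NS1}. The exception is the openness of $\calG$, where radiation has to replace the stability of scattering (Section~\ref{sec:conclusion}).

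\subsection{Further remarks}

\begin{itemize}
 \item[1.] The range \eqref{equ:range} ensures that $H^1\subset L^{2p}$, so that energy estimates suffice throughout. The restriction $p\le3$ for $d=2$ is only used to show that $\calB$ is open.
 \item[2.] The constant $r_0$ comes from a compactness argument. We obtain no explicit lower bound on the radiated energy.
\end{itemize}

\section{Preliminaries} \label{sec:preliminaries}

\subsection{Notation and basic facts}

Constants $c,C>0$ may depend on $d$ and $p$ and may change from line to line. We write $X\lesssim Y$ for $X\le CY$, and $X\simeq Y$ if $X\lesssim Y\lesssim X$. The $L^2(\R^d)$ inner product is $\langle\cdot,\cdot\rangle$. We set $x=(x_1,x')$, $\partial=(\pt,\nabla)$, $\Box=\pt^2-\Delta$, and
\begin{equation*}
 \|\vec u\|_{\calH(\Omega)}^2:=\int_\Omega\bigl(|\partial u|^2+u^2\bigr)\ud x, \qquad f(u):=|u|^{p-1}u, \qquad \gamma:=\min\{1,p-1\}.
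\end{equation*}
Since $H^1\subset L^{2p}$, the map $f\colon H^1\to L^2$ is $C^1$, and for $u,\tilde u$ in a bounded subset of $H^1$,
\begin{equation} \label{equ:holder}
 \|(f'(u)-f'(\tilde u))h\|_{L^2}\lesssim\|u-\tilde u\|_{H^1}^\gamma\|h\|_{H^1}.
\end{equation}
In particular the flow is locally Lipschitz, and a solution can be continued as long as it is bounded in $\calH$. We put
\begin{equation*}
 A:=\|Q\|_{H^1}^2=\|Q\|_{L^{p+1}}^{p+1}, \qquad m(u):=\frac{\|u\|_{L^{p+1}}}{\|Q\|_{L^{p+1}}}, \qquad k_\ast:=\sqrt{1+\nu^2}.
\end{equation*}
The following classical facts \cite{Kwong,Lions,Weinstein,CGNT} are all that we need about $Q$.
\begin{itemize}
 \item[(Q1)] We have $\|u\|_{H^1}^2\ge Am(u)^2$. If $m(u_n)\to1$ and $\|u_n\|_{H^1}^2\to A$, then $\dS(u_n,0)\to0$.
 \item[(Q2)] We have $|\nabla Q|\lesssim Q\lesssim e^{-|x|}$. The $L^2$-normalized eigenfunction $Y$ with $LY=-\nu^2Y$ is positive and radial, and $Y\lesssim_\alpha e^{-\alpha|x|}$ for all $\alpha<k_\ast$.
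 \item[(Q3)] If $\langle h,Y\rangle=0$, then $\langle Lh,h\rangle\ge0$. If also $\langle h,\nabla Q\rangle=0$, then $\langle Lh,h\rangle\gtrsim\|h\|_{H^1}^2$.
\end{itemize}

\subsection{Variational structure}

With $m=m(u)$, the energy can be written as
\begin{equation} \label{equ:energy_m}
 E(\vec u)=\frac12\|\pt u\|_{L^2}^2+\frac12\bigl(\|u\|_{H^1}^2-Am^2\bigr)+A\Bigl(\frac{m^2}2-\frac{m^{p+1}}{p+1}\Bigr).
\end{equation}
Upper bounds on $E$ and $m$ therefore control $\|\vec u\|_\calH$. The last term equals $E(Q)$ for $m=1$. By (Q1), for every $r>0$ there exists $\eta>0$ such that
\begin{equation} \label{equ:gap}
 E(\vec u)\le E(Q)+\eta \quad\text{and}\quad |m(u)-1|\le\eta \quad\Longrightarrow\quad \dS(\vec u)<r.
\end{equation}
Conversely, $|m(u)-1|\lesssim\dS(\vec u)$. Along a solution, $I:=\langle u,\pt u\rangle$ satisfies
\begin{equation} \label{equ:Iprime}
 \begin{aligned}
 I'&=\frac{p+3}2\|\pt u\|_{L^2}^2+\frac{p-1}2\|u\|_{H^1}^2-(p+1)E \\
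 &\ge\frac{p+3}2\|\pt u\|_{L^2}^2+\frac{p-1}2A(m^2-1)-(p+1)\bigl(E-E(Q)\bigr).
 \end{aligned}
\end{equation}

\subsection{Dynamics near the solitons} \label{subsec:ejection}

Let $\delta_0>0$ be small, and let $u$ be a solution with $\dS:=\dS(\vec u(t))\le\delta_0$ on an interval $J$. We replace $u$ by $-u$ if necessary, and we denote translation by $y$ by a subscript. The implicit function theorem gives a decomposition
\begin{equation*}
 u=Q_y+\varphi, \qquad \langle\varphi,\nabla Q_y\rangle=0, \qquad \|(\varphi,\pt u)\|_\calH\simeq\dS, \qquad |\dot y|\lesssim\dS.
\end{equation*}
By \eqref{equ:holder}, the unstable and stable coefficients $a_\pm:=\frac12\langle\varphi\pm\nu^{-1}\pt u,Y_y\rangle$ obey
\begin{equation} \label{equ:apm}
 \dot a_\pm=\pm\nu a_\pm+O(\dS^{1+\gamma}).
\end{equation}
Writing $\perp$ for the component orthogonal to $Y_y$, we have the Taylor expansion
\begin{equation} \label{equ:energy_expansion}
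 E-E(Q)=-2\nu^2a_+a_-+\frac12\langle L_y\varphi^\perp,\varphi^\perp\rangle+\frac12\|(\pt u)^\perp\|_{L^2}^2+O(\dS^{2+\gamma}).
\end{equation}
The next lemma is a version of the ejection lemma of \cite{NS1}.

\begin{lemma} \label{lem:ejection}
The following holds if $\delta_0$ is sufficiently small.
\begin{itemize}
 \item[(i)] Let $\varepsilon>0$ satisfy $E\le E(Q)+\varepsilon^2$, and set $M:=\max\{\varepsilon,|a_+|,|a_-|\}$. Then $\dS\lesssim M\lesssim\varepsilon+\dS$. The interval $J$ is the union of three consecutive, possibly empty, intervals. On the first, $M=|a_-|$ and $-2\nu\le\dot M/M\le-\frac\nu2$. On the second, $M=\varepsilon$. On the third, which is the set where $M=|a_+|$, we have $\frac\nu2\le\dot M/M\le2\nu$.
 \item[(ii)] If $J=[t_1,t_\ast]$ with $\dS(\vec u(t_1))\le\delta_0^2$ and $\dS(\vec u(t_\ast))=\delta_0$, then $m(u(t_\ast))-1$ is nonzero and has the sign of $a_+(t_\ast)$.
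\end{itemize}
\end{lemma}

\begin{proof}
From \eqref{equ:energy_expansion} and (Q3) we get $\dS\lesssim M$, and so $|\dot a_\pm\mp\nu a_\pm|\le\frac\nu4M$. Hence $|a_+|$ is strictly increasing whenever it equals $M$, and $|a_-|$ is strictly decreasing whenever it equals $M$. The condition $M=|a_+|$ is therefore preserved forward in time, and the condition $M=|a_-|$ backward in time. This proves (i).

In the situation of (ii) we have $E-E(Q)\lesssim\delta_0^4$, and integrating \eqref{equ:apm} gives $|a_-(t_\ast)|\lesssim\delta_0^{1+\gamma}$. By \eqref{equ:energy_expansion}, at time $t_\ast$ we have $\|(\varphi^\perp,(\pt u)^\perp)\|_\calH\lesssim\delta_0^{1+\gamma/2}$, whence $|a_+|\simeq\delta_0$. Thus
\begin{equation*}
 \|u\|_{L^{p+1}}^{p+1}-A=(p+1)\langle Q^p,Y\rangle a_++O(\delta_0^{1+\gamma/2})
\end{equation*}
has the sign of $a_+$.
\end{proof}

\section{Approximate Convexity} \label{sec:convexity}

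\subsection{The energy potential}

Fix $m_0>1$ and $\lambda>0$ with $2m_0^{p-1}(1+\lambda)^2<p+1$. In this section $u$ is a solution on some time interval on which
\begin{equation} \label{equ:admissible}
 m(u(t))\le m_0, \qquad E\le E(Q)+1.
\end{equation}
All constants are uniform over such solutions. For a density $a(t,x)$ we define
\begin{equation*}
 [a](t,s):=\int_{\R^d}\psi(s-x_1)a(t,x)\ud x, \qquad \psi(s):=\frac\lambda2\sech^2(\lambda s).
\end{equation*}
With the Lagrangian $\calL:=\frac12((\pt u)^2-|\nabla u|^2-u^2)+\frac1{p+1}|u|^{p+1}$ we set
\begin{equation*}
 \fe:=\bigl[(\pt u)^2-\calL\bigr], \qquad \fj:=-\bigl[\pt u\,\partial_1u\bigr], \qquad \fp:=\bigl[(\partial_1u)^2+\calL\bigr].
\end{equation*}
These are continuous functions, smooth in $s$. The local conservation laws for energy and momentum read
\begin{equation} \label{equ:conservation}
 \pt\fe+\ps\fj=0, \qquad \pt\fj+\ps\fp=0.
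\end{equation}

The function $\zeta=\psi(s-x_1)^{1/2}$ satisfies $|\nabla\zeta|\le\lambda\zeta$. By H\"older's inequality and (Q1),
\begin{equation*}
 \bigl[|u|^{p+1}\bigr]\le\|u\|_{L^{p+1}}^{p-1}\|\zeta u\|_{L^{p+1}}^2\le m_0^{p-1}\|\zeta u\|_{H^1}^2\le m_0^{p-1}(1+\lambda)^2\bigl[|\nabla u|^2+u^2\bigr].
\end{equation*}
By the choice of $m_0$ and $\lambda$ it follows that
\begin{equation} \label{equ:coercive}
 \fe\simeq\bigl[|\partial u|^2+u^2\bigr], \qquad |\fj|\le c_0\fe
\end{equation}
for some $c_0\ge1$. Together with \eqref{equ:conservation} this gives, for $-\infty<s_1<s_2\le\infty$,
\begin{equation} \label{equ:finite_speed}
 \int_{s_1}^{s_2}\fe(t,s)\ud s\le\int_{s_1-c_0|t-t'|}^{s_2+c_0|t-t'|}\fe(t',s)\ud s.
\end{equation}
The exterior energy $\calE(t,s):=\int_s^\infty\fe(t,s')\ud s'$ is nonincreasing in $s$, and for all $R\ge0$,
\begin{equation} \label{equ:exterior}
 \|\vec u(t)\|_{\calH(x_1>s)}^2\lesssim\calE(t,s)\lesssim\|\vec u(t)\|_{\calH(x_1>s-R)}^2+e^{-2\lambda R}.
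\end{equation}
By \eqref{equ:conservation} there is a $C^2$ function $\chi(t,s)$, unique up to a constant, such that
\begin{equation*}
 \ps\chi=-\calE, \qquad \pt\chi=\int_s^\infty\fj(t,s')\ud s'.
\end{equation*}
It is convex in $s$, and $|\pt\chi|\le c_0\calE$. For $0\le\sigma\le1$ we have
\begin{equation*}
 (\pt+\sigma\ps)^2\chi=\fp-2\sigma\fj+\sigma^2\fe=\bigl[(\sigma\pt u+\partial_1u)^2\bigr]+(1-\sigma^2)[\calL].
\end{equation*}
The equation implies $\calL=\frac14\Box(u^2)-\frac{p-1}{2(p+1)}|u|^{p+1}$. Hence,
\begin{equation} \label{equ:pressure}
 (\pt+\sigma\ps)^2\chi\ge\frac{1-\sigma^2}4(\pt^2-\ps^2)[u^2]-\bigl[|u|^{p+1}\bigr].
\end{equation}

\subsection{Convexity at large scales}

Set $\kappa:=\gamma/20$.

\begin{proposition} \label{prop:convexity}
There exists $\ell_0\ge1$ with the following property. Let $u$ satisfy \eqref{equ:admissible} on an interval $[t_0,t_1]$ of length $\ell\ge\ell_0$. Let $0\le\sigma\le1$, $b\in\R$, and $g(t):=\chi(t,b+\sigma t)$. Suppose that $H\ge\exp(-\ell^{1/4})$ and that
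\begin{equation*}
 \calE(t,b+\sigma t-\ell^{1-\kappa})\le H \quad\text{for } t_0\le t\le t_1.
\end{equation*}
Let $\bar g$ be the affine function that agrees with $g$ at $t_0$ and $t_1$. Then
\begin{equation*}
 g(t)\le\bar g(t)+CH\ell^{1-\kappa} \quad\text{for } t_0\le t\le t_1.
\end{equation*}
\end{proposition}

\begin{proof}
Since $\calE\le E$, we may assume that $H\lesssim1$. Put $D:=\ell^{1-\kappa}$ and $R:=\ell^{1/2}$. In the region $s\ge b+\sigma t-D$ we have $-H\le\ps\chi\le0$ and $|\pt\chi|\lesssim H$. Let $\chi_R:=\varrho_R\ast\chi$, where $\varrho_R\ge0$ is a standard mollifier on $\R^2$ supported in $\{|t|+|s|\le R\}$. We consider
\begin{equation*}
 G(t,\xi):=\chi_R(t,b+\sigma t+\xi)-\bar g(t)-\frac{2H}{D}\xi^2-\frac{HD}{\ell^2}(t-t_0)(t_1-t)
\end{equation*}
on the rectangle $t_0+R\le t\le t_1-R$, $|\xi|\le\frac D2$. In view of the Lipschitz bounds on $\chi$, it suffices to show that $\max G\lesssim HD$. This inequality is clear if the maximum is attained at $t=t_0+R$ or at $t=t_1-R$.

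Suppose that it is attained at a point $(t_\ast,\xi_\ast)$ with $t_\ast$ in the interior, and let $s_\ast:=b+\sigma t_\ast+\xi_\ast$. Since $|\ps\chi_R|\le H$, we must have $|\xi_\ast|\le\frac D4$. From $\pt^2G\le0$ we obtain
\begin{equation} \label{equ:touch}
 (\pt+\sigma\ps)^2\chi_R(t_\ast,s_\ast)\le-2HD\ell^{-2}.
\end{equation}

We next show that there is little energy near $(t_\ast,s_\ast)$. By maximality in $\xi$, the convex function
\begin{equation*}
 k(h):=\chi_R(t_\ast,s_\ast+h)-\chi_R(t_\ast,s_\ast)-h\,\ps\chi_R(t_\ast,s_\ast)
\end{equation*}
satisfies $0\le k(h)\le2Hh^2/D$ for $|h|\le\frac D4$. With $R':=(4+2c_0)R\le\frac D8$ we infer
\begin{equation*}
 \int_{-R'}^{R'}(\varrho_R\ast\fe)(t_\ast,s_\ast+h)\ud h=k'(R')-k'(-R')\le\frac{k(2R')+k(-2R')}{R'}\lesssim\frac{HR}D.
\end{equation*}
Hence, at some time within $R$ of $t_\ast$, the integral of $\fe$ over $|s-s_\ast|\le R'-R$ is $O(HR/D)$. By \eqref{equ:finite_speed} and \eqref{equ:coercive},
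\begin{equation} \label{equ:small_local}
 \|\vec u(t)\|_{\calH(|x_1-s_\ast|\le3R)}^2\lesssim\frac{HR}D \quad\text{for all } |t-t_\ast|\le R.
\end{equation}

Now we convolve \eqref{equ:pressure} with $\varrho_R$ and let the derivatives fall on the mollifier. We use $|\varrho_R|\lesssim R^{-2}$, $|(\pt^2-\ps^2)\varrho_R|\lesssim R^{-4}$, the bound \eqref{equ:small_local}, Sobolev embedding on the slab, and the exponential decay of $\psi$. This gives
\begin{equation*}
 (\pt+\sigma\ps)^2\chi_R(t_\ast,s_\ast)\ge-C\frac HD\Bigl(R^{-2}+\Bigl(\frac RD\Bigr)^{\frac{p-1}2}\Bigr)-Ce^{-\lambda R}.
\end{equation*}
Comparing with \eqref{equ:touch} and dividing by $H/D$, we arrive at
\begin{equation*}
 \ell^{-2\kappa}\lesssim\ell^{-1}+\ell^{-(\frac12-\kappa)\frac{p-1}2}+\ell\exp\bigl(\ell^{1/4}-\lambda\ell^{1/2}\bigr).
\end{equation*}
By the choice of $\kappa$, this is false for large $\ell$.
\end{proof}

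\section{Weighted Estimates for the Linear Klein-Gordon Operator} \label{sec:linear}

In this section we prove two estimates for $\Box+1$. Unless indicated otherwise, integrals and $L^2$ norms are taken over $\R^{1+d}$.

\subsection{A Carleman estimate}

Fix $0<\sigma<1$ and $\Lambda\ge1$. For $t>0$ we set
\begin{equation*}
 \xi:=x_1-\sigma t, \qquad \vartheta:=\frac\xi t, \qquad \rho:=\frac{\xi^2}t, \qquad \Omega:=\{t>0,\ 0<\vartheta<\Lambda,\ \rho>\rho_0\}.
\end{equation*}
On $\Omega$ we have $\xi\ge\rho_0/\Lambda$ and $t\ge\rho_0/\Lambda^2$.

\begin{lemma} \label{lem:carleman}
There exist $\tau_0,C>0$, depending on $\sigma$ and $\Lambda$, such that the following holds for $0<\tau\le\tau_0$, $\rho_0\ge2/\tau$, and $N\ge4$. Let $\Phi:=N\log(1+\tau\rho/N)$. Then for all real-valued $z\in C_c^\infty(\Omega)$, the function $w:=e^\Phi z$ satisfies
\begin{equation} \label{equ:carleman}
 \int t^{-2}\bigl(|\partial w|^2+w^2\bigr)\le C\bigl\|e^\Phi(\Box+1)z\bigr\|_{L^2}^2.
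\end{equation}
\end{lemma}

\begin{proof}
Write $\Phi=h(\rho)$, so that $h'=(\frac1\tau+\frac\rho N)^{-1}$. On $\Omega$ we have
\begin{equation*}
 \frac1\rho\le h'\le\min\Bigl\{\tau,\frac N\rho\Bigr\}, \qquad h''=-\frac{(h')^2}N, \qquad |h^{(j)}|\lesssim_jh'\rho^{1-j}, \qquad |\partial^\alpha\rho|\lesssim_\alpha\rho\,\xi^{-|\alpha|}.
\end{equation*}
Hence $|\partial^\alpha\Phi|\lesssim_\alpha h'\rho\,\xi^{-|\alpha|}$ for $|\alpha|\ge1$. We introduce the weight $\mu:=h'\rho/t^2=h'\vartheta^2/t$, which satisfies $t^{-2}\le\mu\le1$ if $\tau_0$ is small. Using $\xi^2=\rho t$, we find
\begin{equation} \label{equ:carleman_errors}
 |\partial\Phi|\lesssim h'\vartheta\lesssim\tau, \qquad (\Box\Phi)^2+|\Box^2\Phi|+\frac1N|\partial\Phi|^4+|\Box\mu|\lesssim\tau\mu.
\end{equation}

Let $w^\sharp:=(\pt w,-\nabla w)$ and $\Phi^\sharp:=(\pt\Phi,-\nabla\Phi)$, and put $X:=\partial\Phi\cdot w^\sharp$ and $\Gamma:=\partial\Phi\cdot\Phi^\sharp$. The conjugated operator splits into a symmetric and an antisymmetric part,
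\begin{equation*}
 e^\Phi(\Box+1)z=P_sw+P_aw, \qquad P_sw:=(\Box+1+\Gamma)w, \qquad P_aw:=-2X-(\Box\Phi)w.
\end{equation*}
Integration by parts gives
\begin{equation*}
 2\int P_sw\,P_aw=\int\Bigl(4\Hess\Phi(w^\sharp,w^\sharp)+4\Hess\Phi(\Phi^\sharp,\Phi^\sharp)w^2-(\Box^2\Phi)w^2\Bigr),
\end{equation*}
where the space-time Hessians are
\begin{equation*}
 \Hess\Phi=h'\Hess\rho-\frac1N\partial\Phi\otimes\partial\Phi, \qquad \Hess\rho=\frac2t\Bigl(\mathrm dx_1-\frac{x_1}t\mathrm dt\Bigr)^2\ge0.
\end{equation*}
Thus $\Hess\rho(w^\sharp,w^\sharp)=2Z^2/t$ with $Z:=-\partial_1w-\frac{x_1}t\pt w$. Since $(P_aw)^2\ge2X^2-(\Box\Phi)^2w^2$ and $N\ge4$, we deduce from \eqref{equ:carleman_errors} that
\begin{equation} \label{equ:carleman1}
 \bigl\|e^\Phi(\Box+1)z\bigr\|_{L^2}^2\ge\|P_sw\|_{L^2}^2+\int\Bigl(X^2+\frac{8h'}tZ^2-C\tau\mu w^2\Bigr).
\end{equation}
A direct computation shows that $X=h'(2\vartheta Z+\vartheta^2\pt w)$. As $h'\rho\ge1$, this yields
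\begin{equation} \label{equ:carleman2}
 \mu(\pt w)^2\le\frac{2X^2}{h'\rho}+\frac{8h'}tZ^2\le2X^2+\frac{8h'}tZ^2.
\end{equation}
Finally, the identity
\begin{equation*}
 \int\mu wP_sw=\int\mu\bigl(-(\pt w)^2+|\nabla w|^2+(1+\Gamma)w^2\bigr)+\frac12\int(\Box\mu)w^2
\end{equation*}
and \eqref{equ:carleman_errors} give $\int\mu(|\nabla w|^2+w^2)\lesssim\int\mu(\pt w)^2+\|P_sw\|_{L^2}^2$. We combine this with \eqref{equ:carleman1} and \eqref{equ:carleman2}, absorb the term $C\tau\mu w^2$, and use $\mu\ge t^{-2}$.
\end{proof}

\subsection{A division lemma}

A function with some exponential decay in $(t,x_1)$ inherits the exponential decay of its source.

\begin{lemma} \label{lem:division}
Let $F=(\Box+1)z$, and suppose that $e^{c(|t|+|x_1|)}z$ and $e^{c(|t|+|x_1|)}F$ are in $L^2$ for some $c>0$. If $e^{\alpha x_1-\beta t}F\in L^2$, then $e^{\theta(\alpha x_1-\beta t)}z\in L^2_tH^1_x$ for all $0\le\theta<1$.
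\end{lemma}

\begin{proof}
Let $(\omega,k_1,k')$ be dual to $(t,x_1,x')$. Let $O\subset\R^2$ be the interior of the convex hull of $[-c,c]^2$ and $(-\beta,\alpha)$. It contains $\theta(-\beta,\alpha)$ for $0\le\theta<1$. For almost every $k'$, the Fourier transform $\hat F(\cdot,\cdot,k')$ is holomorphic in the tube $\R^2+iO$. Moreover, $\hat z(\cdot,\cdot,k')$ is holomorphic near $\R^2$, and there
\begin{equation*}
 \hat F=\Pi\,\hat z, \qquad \Pi:=n^2+k_1^2-\omega^2, \qquad n:=(1+|k'|^2)^{\frac12}.
\end{equation*}
Every complex zero of $\Pi$ has the form $(\omega,k_1)=\pm n(\cosh(a+ib),\sinh(a+ib))$ with $a\in\R$ and $|b|\le\frac\pi2$. Its imaginary part is $\pm n\sin b\,(\sinh a,\cosh a)$. If such a zero lies in the tube, it stays there as $b$ is moved to $0$, because $O$ is convex and contains the origin. For small $b$ the function $\hat F$ vanishes at these points. By the identity theorem in the variable $a+ib$, it vanishes at all zeros of $\Pi$ in the tube. Since $\nabla\Pi\ne0$ at these zeros, $\hat F/\Pi$ is a holomorphic extension of $\hat z$ to the tube.

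To estimate it, we restrict the imaginary parts to a compact subset of $O$ and fix a small $r>0$. Write $\Pi=-(\omega-\omega_0)(\omega+\omega_0)$ with $\omega_0^2=n^2+k_1^2$. One of the three circles of radius $r$, $2r$, $3r$ around $\omega$ has distance at least $\frac r2$ from both $\pm\omega_0$. On that circle we have $|\Pi|\gtrsim1+|k_1|+|k'|$. By the mean value property,
\begin{equation*}
 (1+|k_1|+|k'|)\Bigl|\frac{\hat F}\Pi(\omega,k_1,k')\Bigr|\lesssim\sum_{j=1}^3\int_0^{2\pi}\bigl|\hat F(\omega+jre^{i\phi},k_1,k')\bigr|\ud\phi.
\end{equation*}
The right-hand side is square-integrable in $(\operatorname{Re}\omega,\operatorname{Re}k_1,k')$, locally uniformly in the imaginary parts. The Paley-Wiener theorem for tubes \cite[Chapter~III, \S2]{SW} concludes the proof.
\end{proof}

\section{Radiation from the Unstable Manifold} \label{sec:radiation}

In this section we prove Theorem~\ref{thm:radiation}. Let $W$ be as in its statement, and write
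\begin{equation} \label{equ:v}
 v:=W-Q, \qquad (\Box+1)v=f(Q+v)-f(Q)=:Vv, \qquad |V|\lesssim Q^{p-1}+|v|^{p-1}.
\end{equation}
Since $E(\vec W)=E(Q)$, the solution $W$ satisfies \eqref{equ:admissible} on $\R$. The functions $\calE$ and $\chi$ now refer to $W$, and constants may depend on $W$ and on the speeds under consideration.

\subsection{Asymptotics in the past}

\begin{lemma} \label{lem:past}
There exist $a\ne0$ and $c>0$ such that for $t\le0$,
\begin{equation} \label{equ:past}
 \bigl\|\vec v(t)-ae^{\nu t}(Y,\nu Y)\bigr\|_\calH\lesssim e^{(1+\gamma)\nu t}, \qquad \bigl\|e^{c|x|}(v,\partial v)(t)\bigr\|_{L^2_x}\lesssim e^{\nu t}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{equ:holder} we have $\|(\pt^2+L)v\|_{L^2_x}\lesssim\|\vec v\|_\calH^{1+\gamma}$. Write $\vec v=b(t)(Y,\nu Y)+\vec h$ with $b=\frac12\langle v+\nu^{-1}\pt v,Y\rangle$. By (Q3), the linearized flow grows at most linearly forward in time on the subspace that contains $\vec h$.

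Suppose that $\|\vec v(t)\|_\calH\lesssim e^{\beta t}$ for some $\beta>0$. Duhamel's formula from $-\infty$ gives $\|\vec h(t)\|_\calH\lesssim e^{(1+\gamma)\beta t}$, and we have $\dot b=\nu b+O(e^{(1+\gamma)\beta t})$. If $(1+\gamma)\beta<\nu$, integrating backward from $t=0$ shows that $\beta$ can be replaced by $(1+\gamma)\beta$. After finitely many steps, in which we decrease $\beta$ slightly to avoid equality, we reach $(1+\gamma)\beta>\nu$. Then $e^{-\nu t}b(t)$ has a limit $a$ as $t\to-\infty$. So we may take $\beta=\nu$, and the first estimate follows. If $a=0$, the same integral equations show that $S(t):=\sup_{t'\le t}e^{-\nu t'}\|\vec v(t')\|_\calH$ satisfies $S(t)\lesssim e^{\gamma\nu t}S(t)^{1+\gamma}$. This forces $v\equiv0$, which is excluded.

For the second estimate let $0<c<\min\{\nu,p-1\}$ and $n_K(t):=\|e^{c\min\{|x|,K\}}(v,\partial v)(t)\|_{L^2_x}$. The energy identity for \eqref{equ:v} gives
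\begin{equation*}
 \dot n_K\le cn_K+Ce^{\nu t}+Ce^{(p-1)\nu t}n_K
\end{equation*}
uniformly in $K$. Since $e^{-ct}n_K(t)\to0$ as $t\to-\infty$, Gronwall's inequality yields $n_K(t)\lesssim e^{\nu t}$. We let $K\to\infty$.
\end{proof}

In particular $\calE(0,s)\lesssim e^{-cs}$ for $s\ge0$. By \eqref{equ:finite_speed} we get, with a smaller $c$,
\begin{equation} \label{equ:far}
 \calE(t,s)\lesssim e^{-cs} \quad\text{for } s\ge2c_0t,\ t\ge0.
\end{equation}
We may therefore normalize $\chi(t,s)=\int_s^\infty\calE(t,s')\ud s'$. Then
\begin{equation} \label{equ:chi_to_E}
 (s'-s)\calE(t,s')\le\chi(t,s) \quad\text{for } s<s'.
\end{equation}

We argue by contradiction. After a rotation we may assume that $e=e_1$. By \eqref{equ:exterior}, if the theorem fails, then there exists $0<\sigma_0<\nu/k_\ast$ such that
\begin{equation} \label{equ:nonradiative}
 \lim_{t\to\infty}\calE(t,\sigma t)=0 \quad\text{for all } \sigma>\sigma_0.
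\end{equation}
We assume \eqref{equ:nonradiative} for the rest of this section.

\subsection{Rapid decay}

\begin{lemma} \label{lem:rapid}
For all $j\ge0$ and $\sigma_0<\sigma<1$ we have $\calE(t,s)\lesssim_{j,\sigma}s^{-j}$ for $t\ge0$ and $s\ge1+\sigma t$.
\end{lemma}

\begin{proof}
The claim is trivial for $j=0$. We assume it for some $j$ and all $\sigma$, and we prove it for $j+\kappa$. Fix $\sigma_0<\sigma<\sigma'<\sigma''<1$. For large $b$ we set
\begin{equation*}
 g(t):=\chi(t,b+\sigma t), \qquad t_k:=(2^k-1)b, \qquad \Delta_k:=\frac{g(t_{k+1})-g(t_k)}{t_{k+1}-t_k}, \quad k\ge0.
\end{equation*}
The interval $[t_k,t_{k+2}]$ has length $\ell=3\cdot2^kb$. On it, $b+\sigma t-\ell^{1-\kappa}$ exceeds $\frac12(\sigma_0+\sigma)t$ by a fixed multiple of $\ell$. By the induction hypothesis, Proposition~\ref{prop:convexity} applies with $H\simeq\ell^{-j}$. Evaluating its conclusion at $t_{k+1}$, we obtain
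\begin{equation*}
 \Delta_k\le\Delta_{k+1}+C(2^kb)^{-j-\kappa}.
\end{equation*}
Since $|g'(t)|\lesssim\calE(t,\sigma t)$, assumption \eqref{equ:nonradiative} implies $\Delta_k\to0$. Summing from infinity gives $\Delta_k\le C(2^kb)^{-j-\kappa}$. As $g(0)\lesssim e^{-cb}$, we conclude that $g(t_k)\lesssim_kb^{1-j-\kappa}$.

Now fix $k$ with $(\sigma'-\sigma)(2^k-1)\ge1$, so that $b+\sigma t_k\le\sigma't_k$. Letting $b$ vary, we find $\chi(t,\sigma't)\lesssim t^{1-j-\kappa}$ for all large $t$. By \eqref{equ:chi_to_E} we get $\calE(t,\sigma''t)\lesssim t^{-j-\kappa}$. Together with \eqref{equ:far}, this is the claim for $j+\kappa$ and the arbitrary speed $\sigma''$.
\end{proof}

\subsection{Exponential decay}

\begin{lemma} \label{lem:exponential}
For every $\sigma_0<\sigma<1$ there exists $c>0$ such that
\begin{equation*}
 \sup_{t\in\R}\,\bigl\|e^{c(|t|+|x_1|)}(v,\partial v)(t)\bigr\|_{L^2_x(x_1>\sigma t)}<\infty.
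\end{equation*}
\end{lemma}

\begin{proof}
Fix $\sigma_0<\sigma<1$. We use the notation of Lemma~\ref{lem:carleman}. By \eqref{equ:far} we can choose $\Lambda\ge3$ such that $\|\vec W(t)\|_{\calH(\vartheta>\Lambda-2)}\lesssim e^{-t}$. Next we choose $\tau\le\tau_0$ with $\tau\Lambda^2\le\frac12$, and then a large $\rho_0$. Let $\zeta$ be a smooth function with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. We define
\begin{equation*}
 \Theta:=\zeta(\rho-\rho_0)\,\zeta(\Lambda-\vartheta) \ \text{ on } \Omega, \qquad \Theta:=0 \ \text{ elsewhere}, \qquad z:=\Theta W.
\end{equation*}
The first and second derivatives of $\Theta$ are bounded, and
\begin{equation*}
 (\Box+1)z=|W|^{p-1}z+[\Box,\Theta]W.
\end{equation*}
By Lemma~\ref{lem:rapid}, the functions $z$, $\partial z$, and $(\Box+1)z$ remain in $L^2$ after multiplication by any power of $t$. Since $e^\Phi\lesssim_Nt^N$ on $\Omega$, truncation and mollification show that \eqref{equ:carleman} holds for $z$.

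The commutator is supported where $\rho\le\rho_0+2$ or $\vartheta\ge\Lambda-2$. Since $\Phi\le\tau\rho$, the weight $e^\Phi$ is bounded in the first region and is at most $e^{t/2}$ in the second. Hence $\|e^\Phi[\Box,\Theta]W\|_{L^2}$ is bounded independently of $N$. For the potential term, Lemma~\ref{lem:rapid} and the embedding $H^1\subset L^{2p}$ give
\begin{equation*}
 \bigl\||W|^{p-1}w\bigr\|_{L^2}^2\lesssim\int t^{-3}\|w(t)\|_{H^1}^2\ud t\le\frac{\Lambda^2}{\rho_0}\int t^{-2}\|w(t)\|_{H^1}^2\ud t.
\end{equation*}
This is absorbed by the left-hand side of \eqref{equ:carleman} if $\rho_0$ is large. Letting $N\to\infty$, we obtain
\begin{equation*}
 \int t^{-2}e^{2\tau\rho}\bigl(|\partial z|^2+z^2\bigr)<\infty.
\end{equation*}

For $\sigma'>\sigma$ we have $\rho\ge(\sigma'-\sigma)^2t$ in the region $x_1\ge\sigma't$. By \eqref{equ:exterior} and the choice of $\Lambda$, it follows that for every $\sigma'>\sigma$ there is $c>0$ with $\int_0^\infty e^{ct}\calE(t,\sigma't)\ud t<\infty$. Averaging \eqref{equ:finite_speed} over $t'\in[t-1,t]$ gives $\calE(t,\sigma''t)\lesssim e^{-ct}$ for $\sigma''>\sigma'$. Since $\sigma$ was arbitrary, the lemma follows from this bound, \eqref{equ:far}, and (Q2) for $t\ge0$, and from \eqref{equ:past} for $t\le0$.
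\end{proof}

\subsection{Improving the exponent}

\begin{lemma} \label{lem:large_exponent}
There exists $\alpha_1>k_\ast$ such that $e^{\alpha_1x_1-\beta t}v\in L^2((-\infty,0);H^1)$ for all $\beta<\nu$.
\end{lemma}

\begin{proof}
Fix $\sigma_0<\sigma<\nu/k_\ast$. With $\zeta$ as above, let $z:=\zeta(x_1-\sigma t)v$. Then
\begin{equation*}
 F:=(\Box+1)z=Vz+[\Box,\zeta(x_1-\sigma t)]v.
\end{equation*}
We claim that $e^{\alpha x_1-\beta t}z\in L^2_tH^1_x$ for all $(\alpha,\beta)$ in
\begin{equation*}
 \calD:=\{0<\beta<\nu,\ 0\le\alpha<\beta/\sigma\}.
\end{equation*}
For $\alpha=0$ this follows from $\|\vec v(t)\|_\calH\lesssim\min\{1,e^{\nu t}\}$. On the support of the commutator, the weight is comparable to $e^{-(\beta-\alpha\sigma)t}$, where $0<\beta-\alpha\sigma<\nu$. So the weighted commutator is in $L^2$ for all $(\alpha,\beta)\in\calD$. By Lemma~\ref{lem:exponential} and \eqref{equ:v} there is $c_1>0$ such that $e^{c_1|x_1|}V(t)$ is bounded in $L^{2p/(p-1)}(x_1>\sigma t)$, uniformly in $t$. Hence,
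\begin{equation*}
 \bigl\|e^{\alpha x_1-\beta t}Vz\bigr\|_{L^2}\lesssim\bigl\|e^{\alpha'x_1-\beta t}z\bigr\|_{L^2_tH^1_x} \quad\text{if } |\alpha-\alpha'|\le c_1.
\end{equation*}

Suppose that the claim holds on $\calD\cap\{\alpha\le\alpha_0\}$. Then $e^{\alpha x_1-\beta t}F\in L^2$ on $\calD\cap\{\alpha\le\alpha_0+c_1\}$. The remaining hypotheses of Lemma~\ref{lem:division} hold by Lemma~\ref{lem:exponential}. Every point of $\calD\cap\{\alpha\le\alpha_0+\frac{c_1}2\}$ is a multiple, by a factor less than one, of a point of $\calD\cap\{\alpha\le\alpha_0+c_1\}$. So the claim holds for $\alpha\le\alpha_0+\frac{c_1}2$, and by induction on all of $\calD$.

Now choose $k_\ast<\alpha_1<\nu/\sigma$. It suffices to consider $\beta$ close to $\nu$, and then $(\alpha_1,\beta)\in\calD$. For $t\le0$ the function $v-z$ is supported in $x_1\le2$, where \eqref{equ:past} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:radiation}}

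By Lemma~\ref{lem:large_exponent}, the second estimate in \eqref{equ:past}, and H\"older's inequality, there is $c_2>0$ such that
\begin{equation} \label{equ:n}
 n(t):=\bigl\|(1+e^{k_\ast x_1})e^{2c_2|x|}v(t)\bigr\|_{H^1} \quad\text{satisfies}\quad e^{-\beta t}n\in L^1(-\infty,0) \ \text{ for all } \beta<\nu.
\end{equation}
We show that this is incompatible with $a\ne0$. For $1<\alpha<k_\ast$ let $\beta:=\sqrt{\alpha^2-1}\in(0,\nu)$ and
\begin{equation*}
 q_\alpha(t):=\int_{\R^d}e^{\alpha x_1}v\ud x, \qquad g_\alpha(t):=\int_{\R^d}e^{\alpha x_1}Vv\ud x, \quad t<0.
\end{equation*}
All bounds below are uniform in $\alpha$. We have $|q_\alpha|+|g_\alpha|\lesssim n$, and \eqref{equ:v} gives $\ddot q_\alpha-\beta^2q_\alpha=g_\alpha$ in the sense of distributions. By \eqref{equ:n} we may test this equation against $\zeta(-t)e^{-\beta t}$. Since $e^{-\beta t}$ solves the homogeneous equation, we get
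\begin{equation} \label{equ:bounded}
 \Bigl|\int_{-\infty}^0\zeta(-t)e^{-\beta t}g_\alpha(t)\ud t\Bigr|\lesssim\int_{-2}^{-1}n(t)\ud t\lesssim1.
\end{equation}

On the other hand, write
\begin{equation*}
 g_\alpha(t)=aK_\alpha e^{\nu t}+r_\alpha(t), \qquad K_\alpha:=p\int_{\R^d}e^{\alpha x_1}Q^{p-1}Y\ud x\ge K_0>0.
\end{equation*}
To estimate $r_\alpha$ we split the integrals at $|x|=\theta|t|$, where $\theta:=\gamma\nu/(4k_\ast)$. By \eqref{equ:holder} and \eqref{equ:past},
\begin{equation*}
 \bigl\|Vv-ae^{\nu t}pQ^{p-1}Y\bigr\|_{L^2_x}\lesssim e^{(1+\gamma)\nu t}.
\end{equation*}
Since the $L^2$ norm of $e^{k_\ast|x|}$ on the inner region is $O(e^{2k_\ast\theta|t|})$, this region contributes $O(e^{(1+\gamma/2)\nu t})$. In the outer region we estimate the two terms separately. The first contributes $O(e^{c_2\theta t}n(t))$. The second contributes $O(e^{(\nu+c)t})$, because $e^{k_\ast|x|}Q^{p-1}Y$ decays exponentially by (Q2). By \eqref{equ:n} it follows that $e^{-\nu t}r_\alpha$ is bounded in $L^1(-\infty,0)$. Therefore,
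\begin{equation*}
 \int_{-\infty}^0\zeta(-t)e^{-\beta t}g_\alpha(t)\ud t=\frac{aK_\alpha}{\nu-\beta}+O(1).
\end{equation*}
As $\alpha\uparrow k_\ast$ we have $\beta\uparrow\nu$, and we reach a contradiction to \eqref{equ:bounded}. \qed

\section{The One-Pass Theorem} \label{sec:onepass}

\subsection{Irreversibility}

We fix a small $\delta_0$ as in Lemma~\ref{lem:ejection}. The next proposition says that a solution which leaves $\calS$ on the side of global existence spreads linearly, and never concentrates again.

\begin{proposition} \label{prop:irreversible}
There exists $0<r_1<\delta_0$ with the following property. Let $u$ be a solution on $[t_1,t_2]$ with $\dS(\vec u(t_1))\le r_1$ and $m(u(t))\le1+r_1$ for all $t$. Suppose that there is a first time $t_\ast$ with $\dS(\vec u(t_\ast))=\delta_0$, and that $t_2-t_\ast\ge1/r_1$. Then
\begin{equation*}
 \|\vec u(t_2)\|_{\calH(|x-y|>r_1(t_2-t_\ast))}\ge r_1 \quad\text{for all } y\in\R^d.
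\end{equation*}
\end{proposition}

\begin{proof}
Otherwise there are $r_n\to0$ and solutions $u_n$ on $[s_n,T_n]$ that satisfy the hypotheses with $r_n$ in place of $r_1$ and with $t_\ast=0$, and there are points $y_n$ with
\begin{equation} \label{equ:concentrated}
 \|\vec u_n(T_n)\|_{\calH(|x-y_n|>r_nT_n)}<r_n.
\end{equation}
Note that $T_n\to\infty$ and $E(\vec u_n)\to E(Q)$.

\medskip
\noindent\textbf{Step 1: Convergence to the unstable manifold.}
We apply Lemma~\ref{lem:ejection}(i) on $[s_n,0]$, taking for $\varepsilon$ a large multiple $\varepsilon_n$ of $r_n$. Then $M(s_n)=\varepsilon_n$, while $M(0)\simeq\delta_0$. So the third interval is $[s_n',0]$ with $s_n'\to-\infty$, and on it $\dS(\vec u_n(t))\lesssim\delta_0e^{\nu t/2}$. The velocity of the center obeys the same bound. After a change of sign and a translation, we may assume that the soliton is $+Q$ and that its center at time $s_n'$ is the origin. Then
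\begin{equation} \label{equ:un_past}
 \|\vec u_n(t)-(Q,0)\|_\calH\lesssim\delta_0e^{\nu t/2} \quad\text{for } s_n'\le t\le0.
\end{equation}
By the theorems of Arzel\`a-Ascoli and Rellich, a subsequence converges, weakly in $\calH$ for each $t\le0$, to a solution $W$ that obeys \eqref{equ:un_past} on $(-\infty,0]$. In particular $E(\vec W)=E(Q)$. The Brezis-Lieb lemma~\cite{BL} gives
\begin{equation*}
 E(\vec u_n(0))=E(\vec W(0))+E\bigl(\vec u_n(0)-\vec W(0)\bigr)+o(1).
\end{equation*}
Since $\vec u_n(0)-\vec W(0)=O(\delta_0)$ and the energy is coercive near the origin, the convergence at $t=0$ is strong. Hence $\dS(\vec W(0))=\delta_0$, and so $W\not\equiv Q$. The solutions $u_n$ are uniformly bounded in $\calH$. Therefore $W$ is global, $\vec u_n\to\vec W$ in $\calH$ locally uniformly on $[0,\infty)$, and $m(W(t))\le1$ for all $t$. Thus $W$ satisfies the hypotheses of Theorem~\ref{thm:radiation}.

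\medskip
\noindent\textbf{Step 2: The limit does not radiate.}
After passing to a subsequence and reflecting in $x_1$ if necessary, we have $y_n\cdot e_1\le0$. For large $n$ the solution $u_n$ satisfies \eqref{equ:admissible}. Let $\calE_n$ and $\chi_n$ be the associated functions. Fix $0<\sigma<1$ and set $g_n(t):=\chi_n(t,\sigma t)-\chi_n(0,0)$.

By \eqref{equ:concentrated} and \eqref{equ:exterior} we have $\calE_n(T_n,\frac12\sigma T_n)\to0$. Let $\theta:=\sigma/(2+2c_0)$. Then \eqref{equ:finite_speed} shows that $\calE_n(t,\sigma t)\to0$ uniformly for $(1-\theta)T_n\le t\le T_n$. Consequently,
\begin{equation*}
 g_n(T_n)-g_n((1-\theta)T_n)=o(T_n).
\end{equation*}
Proposition~\ref{prop:convexity} on $[0,T_n]$ with $H\simeq1$ gives $g_n((1-\theta)T_n)\le(1-\theta)g_n(T_n)+CT_n^{1-\kappa}$. It follows that $g_n(T_n)\le o(T_n)$. The same proposition on $[0,t']$ gives
\begin{equation*}
 \frac{g_n(t)}t\le\frac{g_n(t')}{t'}+Ct^{-\kappa} \quad\text{for } \ell_0\le t\le t'\le\min\{2t,T_n\}.
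\end{equation*}
The errors are summable over dyadic scales, so $g_n(t)/t\le o(1)+Ct^{-\kappa}$ for $\ell_0\le t\le T_n$. In the limit $n\to\infty$ we find that the potential of $W$ satisfies $\chi(t,\sigma t)\lesssim t^{1-\kappa}$ for $t\ge\ell_0$. By \eqref{equ:chi_to_E} we conclude that $\calE(t,2\sigma t)\to0$. Since $\sigma>0$ is arbitrary, this contradicts Theorem~\ref{thm:radiation}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:onepass}}

It suffices to show that for small $r_0$ the solution satisfies $\dS<\delta_0$ on $[t_1,t_2]$. Indeed, Lemma~\ref{lem:ejection}(i) with $\varepsilon\simeq r$ then shows that $M$ attains its maximum at an endpoint, whence $\dS\lesssim r$.

Suppose instead that there are solutions $u_n$ on compact intervals $J_n$ such that $\dS(\vec u_n)$ tends to zero at both endpoints, but reaches $\delta_0$ in between. Then $E(\vec u_n)\to E(Q)$. We claim that
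\begin{equation} \label{equ:m_to_1}
 \limsup_{n\to\infty}\,\sup_{t\in J_n}m(u_n(t))\le1.
\end{equation}
If not, there are $c>0$ and times $t_n$ with $m(u_n(t_n))=1+c$ along a subsequence. Choose $\eta_n\downarrow0$ so slowly that $m(u_n)<1+\eta_n$ at the endpoints of $J_n$ and $E(\vec u_n)-E(Q)=o(\eta_n)$. Let $J_n'$ be the maximal interval around $t_n$ on which $m(u_n)\ge1+\eta_n$. By \eqref{equ:Iprime} we have $I_n'\gtrsim m(u_n)-1$ on $J_n'$. At the endpoints of $J_n'$ we have $\|\pt u_n\|_{L^2}\to0$ by \eqref{equ:energy_m}, and hence $I_n\to0$. Therefore
\begin{equation*}
 \int_{J_n'}\bigl(m(u_n)-1\bigr)\ud t\to0.
\end{equation*}
However, $\vec u_n(t_n)$ is bounded in $\calH$. By local well-posedness, $\vec u_n$ stays bounded on an interval of fixed length around $t_n$, and by interpolation $u_n$ is equicontinuous there with values in $L^{p+1}$. So $m(u_n)\ge1+\frac c2$ on an interval of fixed length. This contradiction proves \eqref{equ:m_to_1}.

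By the continuity of the flow at $\calS$, the time between the first exit and the right endpoint of $J_n$ tends to infinity. Thus Proposition~\ref{prop:irreversible} applies to $u_n$ for large $n$. Its conclusion is incompatible with $\dS(\vec u_n)\to0$ at the right endpoint. \qed

\section{Conclusion of the Proof of Theorem~\ref{thm:main}} \label{sec:conclusion}

We decrease the constant $r_0$ of Theorem~\ref{thm:onepass} so that $r_0\le\min\{r_1,\delta_0^2\}$ and $C_0r_0<\delta_0$. Let $0<\eta<1$ be given by \eqref{equ:gap} for $r=r_0$. We take $\varepsilon_0$ small in terms of these constants. All solutions in this section lie in $\calH^\varepsilon$ with $\varepsilon\le\varepsilon_0$.

\subsection{The trichotomy}

Suppose first that $\dS(\vec u(t_n))\le r_0$ along a sequence $t_n\to T_+$. By Theorem~\ref{thm:onepass} we have $\dS<\delta_0$ on $[t_1,T_+)$, so $T_+=\infty$. In Lemma~\ref{lem:ejection}(i) the first interval must then be bounded and the third must be empty. Hence $M=\varepsilon$ for large $t$, and ($\calT$) holds.

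Otherwise $\dS>r_0$ on some interval $[t_0,T_+)$. By \eqref{equ:gap}, either $m<1-\eta$ or $m>1+\eta$ on this whole interval. In the first case the solution is bounded, and ($\calG$) holds. In the second case we use the concavity argument of \cite{Levine,PS}. By \eqref{equ:Iprime}, the function $y=\|u\|_{L^2}^2$ satisfies $\ddot y\ge(p+3)\|\pt u\|_{L^2}^2+c$, and hence $y\ddot y\ge\frac{p+3}4\dot y^2$. If $T_+=\infty$, then $y^{-(p-1)/4}$ is positive, concave, and eventually strictly decreasing, which is impossible. So ($\calB$) holds. The three cases exclude one another once $C\varepsilon_0<r_0$.

\subsection{Openness of $\calB$ and $\calG$}

We claim that
\begin{equation} \label{equ:divergence}
 T_+<\infty \quad\Longrightarrow\quad \int_0^{T_+}\|\vec u(t)\|_\calH^2\ud t=\infty.
\end{equation}
For $p\le3$ this follows from $\frac{\mathrm d}{\mathrm dt}\|\vec u\|_\calH\lesssim(1+\|\vec u\|_\calH^2)\|\vec u\|_\calH$. For $d=1$ we use an idea of Cazenave~\cite{Caz}. With $q=\frac{p+3}2$, energy conservation gives
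\begin{equation*}
 \frac{\mathrm d}{\mathrm dt}\|u\|_{L^q}^q\lesssim\|u\|_{L^{p+1}}^{(p+1)/2}\|\pt u\|_{L^2}\lesssim|E|+\|\vec u\|_\calH^2.
\end{equation*}
If the integral in \eqref{equ:divergence} were finite, then $u$ would be bounded in $L^q$. The inequality $\|u\|_{L^\infty}^{1+q/2}\lesssim\|u\|_{L^q}^{q/2}\|u\|_{H^1}$ would give $\|u\|_{L^{p+1}}^{p+1}\lesssim\|u\|_{H^1}^{2(p-1)/(p+7)}$. The exponent is less than $2$, so $\vec u$ would be bounded in $\calH$. This proves \eqref{equ:divergence}.

By \eqref{equ:Iprime}, every solution in $\calB$ therefore satisfies $I(t)\to\infty$ as $t\to T_+$. Let $C_1$ be the supremum of $I$ over the bounded set $\{m\le2,\ E\le E(Q)+1\}$. Whenever $I>C_1$ we have $m>2$ and $I'>0$. So the open condition $I>C_1$ persists forward in time, and it excludes ($\calG$) and ($\calT$). Thus $\calB$ is open.

Next, let $\vec u(0)\in\calG$. After a time translation we may assume that $m(u)<1-\eta$ for all $t\ge0$. Suppose that $\vec u_n(0)\to\vec u(0)$ with $\vec u_n(0)\notin\calG$. By the trichotomy there is a first time $T_n$ with $m(u_n(T_n))=1-\frac\eta2$, and $T_n\to\infty$. By \eqref{equ:gap} we have $\dS(\vec u_n(T_n))<r_0$. On $[0,T_n]$ we have $\dS(\vec u_n)\gtrsim\eta\gg\varepsilon$. By Lemma~\ref{lem:ejection}(i), any subinterval on which $\dS(\vec u_n)\le\delta_0$ has bounded length. Going backward from $T_n$, the solution thus reaches $\dS=\delta_0$ within a bounded time. Proposition~\ref{prop:irreversible}, applied backward in time on $[0,T_n]$, gives
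\begin{equation*}
 \|\vec u_n(0)\|_{\calH(|x|>r_1(T_n-C))}\ge r_1.
\end{equation*}
This contradicts the convergence of $\vec u_n(0)$ in $\calH$. Thus $\calG$ is open.

\subsection{The threshold}

We use an invariant cone, as in \cite{BJ,NS3}. For $h=(h_1,h_2)\in\calH$ and a center $y$, set
\begin{equation*}
 b_\pm:=\tfrac12\langle h_1\pm\nu^{-1}h_2,Y_y\rangle, \qquad \fq:=b_-^2+\langle(L_y+\nu^2)h_1^\perp,h_1^\perp\rangle+\|h_2^\perp\|_{L^2}^2.
\end{equation*}
By (Q3) we have $\|h\|_\calH^2\simeq b_+^2+\fq$.

\begin{lemma} \label{lem:cone}
Given $C_2$, the following holds if $\varepsilon_0$ is small. Let $u$ be a solution near the translates of $+Q$, with center $y(t)$, such that $\dS(\vec u(t))\le C_2\varepsilon$ for all $t\ge t_0$. Let $\tilde u$ be another solution and $h:=(\tilde u-u,\pt\tilde u-\pt u)$. Suppose that $0<\|h\|_\calH\le\varepsilon$ and $\fq\le b_+^2$ at time $t_0$. Then $\tilde u$ satisfies \emph{($\calB$)} if $b_+(t_0)>0$, and \emph{($\calG$)} if $b_+(t_0)<0$.
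\end{lemma}

\begin{proof}
Fix a small $\delta_1\ll r_0$, and let $C_2\varepsilon_0+\varepsilon_0\ll\delta_1$. As long as $\|h\|_\calH\le\delta_1$, we have $\|(\pt^2+L_{y(t)})h_1\|_{L^2}\lesssim\delta_1^\gamma\|h\|_\calH$ by \eqref{equ:holder}. Moreover, $|\dot y|\le\delta_1$, and $\nabla(Q^{p-1})$ is bounded by (Q2). Since $2\nu^2\langle h_1^\perp,h_2^\perp\rangle\le\nu\fq$, the energy identity gives
\begin{equation*}
 \dot\fq\le\nu\fq+C\delta_1^\gamma\|h\|_\calH^2, \qquad |\dot b_+-\nu b_+|\lesssim\delta_1^\gamma\|h\|_\calH.
\end{equation*}
The ratio $\Xi:=\fq/b_+^2$ therefore satisfies $\dot\Xi\le-\nu\Xi+C\delta_1^\gamma(1+\Xi)^2$. So the condition $\Xi\le1$ persists, and $|b_+|$ grows at a rate between $\frac\nu2$ and $2\nu$. Hence $\|h(t_1)\|_\calH=\delta_1$ at some time $t_1$ with $t_1-t_0\gtrsim\log(\delta_1/\varepsilon)$, and by then $\Xi\le\frac14$.

At time $t_1$ we have $\dS(\tilde u,\pt\tilde u)\le r_0$. The center of $\tilde u$ is $y+O(\delta_1)$, and $\langle\nabla Q,Y\rangle=0$. So the coefficients of $\tilde u$ from Subsection~\ref{subsec:ejection} are $a_\pm=b_\pm+O(C_2\varepsilon+\delta_1^2)$. Thus $M=|a_+|$, and $a_+$ has the sign of $b_+(t_0)$. By Lemma~\ref{lem:ejection}, the solution $\tilde u$ reaches $\dS=\delta_0$ with $m-1$ of that sign. By Theorem~\ref{thm:onepass} it never returns to $\{\dS\le r_0\}$, so $m-1$ keeps its sign. The proof of the trichotomy now gives the claim.
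\end{proof}

Let $u$ satisfy ($\calT$), say near $+Q$. Choose $t_0$ such that $\dS(\vec u(t))\le C\varepsilon$ for $t\ge t_0$, and let $y=y(t_0)$. For a small absolute constant $\theta$ and a sufficiently small $\varrho\ll\varepsilon$, consider the neighborhood of $\vec u(t_0)$ in $\calH^\varepsilon$ formed by the data
\begin{equation*}
 \vec u(t_0)+s(Y_y,\nu Y_y)+h', \qquad |s|\le\varrho, \quad b_+(h')=0, \quad \|h'\|_\calH\le\theta\varrho.
\end{equation*}
By Lemma~\ref{lem:cone}, the data with $s=\varrho$ lie in $\calB$, and those with $s=-\varrho$ lie in $\calG$. Since these sets are open and disjoint, for each $h'$ there is a value $s=s(h')$ for which the data lie in $\calT$. By Theorem~\ref{thm:onepass}, the corresponding solutions satisfy $\dS\le C_0(C+1)\varepsilon$ for all $t\ge t_0$. So each of them can play the role of $u$ in Lemma~\ref{lem:cone}, with a center that is $y+O(\varrho)$ at time $t_0$.

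Applying the lemma to data with the same $h'$ shows that the data with $s>s(h')$ lie in $\calB$ and those with $s<s(h')$ lie in $\calG$. Applying it to two trapped solutions shows that $|s(h')-s(h'')|\le\theta^{-1}\|h'-h''\|_\calH$. Hence $\calT$ is a Lipschitz hypersurface and the common boundary of $\calB$ and $\calG$.

\subsection{The nine sets}

The statements for negative times follow by time reversal. For small $\varrho$, consider the square of data
\begin{equation*}
 (Q,0)+b_+(Y,\nu Y)+b_-(Y,-\nu Y), \qquad |b_+|,|b_-|\le\varrho.
\end{equation*}
Time reversal exchanges $b_+$ and $b_-$. By Lemma~\ref{lem:cone} with $u=Q$, the sides $b_+=\varrho$ and $b_+=-\varrho$ have forward behavior ($\calB$) and ($\calG$), respectively. Likewise, the sides $b_-=\varrho$ and $b_-=-\varrho$ have backward behavior ($\calB$) and ($\calG$). The corners realize four combinations. By openness and connectedness, each side contains a point that is trapped in the other time direction, which gives four more. The soliton itself is the ninth. This completes the proof of Theorem~\ref{thm:main}. \qed

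\end{document}
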